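\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}
\title{Symplectic fillings of reversed links of rational surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the minimal strong symplectic fillings of every contact structure on the link of a rational surface singularity with its orientation reversed. These manifolds include the lens spaces, the Seifert fibered spaces over $S^2$ with $e_0\geq 0$, and graph manifolds with arbitrarily many Seifert pieces. Each filling is deformation equivalent to an explicit Weinstein domain, described by cutting the resolution graph into paths and triangulating a polygon for each path. We also determine when two of these domains are diffeomorphic. The main step is a splitting theorem which needs no mixed torus, and so applies to universally tight structures as well.
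\end{abstract}
\maketitle

\section{Introduction and statement of results}

The symplectic fillings of a lens space are known for all of its tight contact structures. Lisca \cite{Lis} found those of the universally tight structure (see also \cite{BO}), and the following theorem reduces the other cases to his.

\begin{theorem}[{Christian--Li \cite[Theorem 1.4]{CL}, Etnyre--Roy \cite{ER}}]\label{thm:CL}
A strong or exact filling of a virtually overtwisted lens space can be built by adding Weinstein $2$-handles to a filling, of the same kind, of a connected sum of universally tight lens spaces.
\end{theorem}

The handles are explicit, so this yields a list of the fillings up to diffeomorphism. Both proofs use Menke's decomposition \cite{CM}, which cuts a filling along a solid torus bounded by a \emph{mixed torus}. A mixed torus has a virtually overtwisted neighborhood, and the method stops when no such torus remains. For lens spaces Lisca's theorem then takes over. Already for Seifert fibered spaces with three singular fibers and $e_0\geq0$, the reduction in \cite{CL} ends at universally tight structures whose fillings it leaves undetermined.

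Lens spaces, and these Seifert fibered spaces, are links of rational surface singularities with the orientation reversed. We give a complete classification for all such manifolds, with no hypothesis on the contact structure. Throughout, contact structures are positive and cooriented, fillings are strong, and diffeomorphisms preserve orientation.

\subsection{Plumbed manifolds}
Let $G$ be a finite tree with an integer weight $b_v$ at each vertex. Let $X_G$ be the plumbing of spheres $B_v$ with $B_v^2=-b_v$, and put $M_G=-\partial X_G$. This manifold is a union of circle bundles $M_v\to\Sigma_v$, where $\Sigma_v$ is a sphere with one hole for each edge at $v$. We orient the fiber $f_v$ as a meridian of $B_v$, so that $b_vf_v=\sum_{w\sim v}f_w$ in $H_1(M_v)$. On the torus $T_{vw}=M_v\cap M_w$, the classes $f_v,f_w$ form a basis. As we pass from $M_v$ to $M_w$, the characteristic slope of a torus-invariant contact structure turns in the direction given by the order
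\begin{equation}\label{eq:turn}
f_v,\quad f_v+f_w,\quad f_w,\quad f_w-f_v .
\end{equation}

\begin{definition}\label{def:marking}
We call $G$ \emph{sided} if the edges at each vertex have been divided into two sets, possibly empty, called the \emph{sides} of that vertex. A \emph{marking of type $G$} on a contact manifold $(M,\xi)$ is a decomposition of $M$ as above such that
\begin{enumerate}
\item $\xi$ is invariant under the circle action on each $M_v$, and under the torus action generated by the two circles near each $T_{vw}$;
\item the Legendrian fibers of $M_v$ are those over a single circle $\gamma_v\subset\Sigma_v$, which separates the holes according to the sides of $v$;
\item the characteristic foliation of $T_{vw}$ is directed by a positive combination of $f_v$ and $f_w$.
\end{enumerate}
Reversing all the fibers is not regarded as changing the marking. A \emph{marked filling} of $G$ is a filling with such a marking on its boundary. Two are \emph{equivalent} if, after a diffeomorphism, they are joined by a deformation of marked fillings.
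\end{definition}

Away from $\gamma_v$ we have $\xi=\ker(d\theta+\beta)$, where $d\beta$ is an area form with infinite area near $\gamma_v$. The boundary slopes can therefore be prescribed freely. By Lutz's description of invariant contact structures \cite{Lut}, every sided tree determines a marked contact manifold $(M_G,\xi_G)$, unique up to isomorphism.

\begin{definition}\label{def:tri}
A path in $G$ with at least one edge is \emph{straight} if its two edges at each interior vertex lie on opposite sides. A \emph{triangulation} $\Delta$ of $G$ consists of
\begin{itemize}
\item a partition of the edges of $G$ into straight paths;
\item for each of these paths $v_1,\dots,v_k$ with $k\geq3$, a triangulation by diagonals of the polygon with vertices $v_1,\dots,v_k$.
\end{itemize}
Let $n_v$ be the number of triangles containing $v$ plus the number of paths ending at $v$. We call $\Delta$ \emph{admissible} if $n_v\leq b_v$ for every $v$.
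\end{definition}

Suppose that $G$ is the union of sided trees $G'$ and $G''$ meeting in one vertex $v$, with $b_v=b_v'+b_v''$. Given marked fillings of $G'$ and $G''$, we join them by a round symplectic $1$-handle along Legendrian fibers at $v$. This is a Weinstein $1$-handle followed by a Weinstein $2$-handle \cite{Avd}. The result is a marked filling of $G$, which we call the \emph{fiber sum}.

Now let $\Delta$ be admissible. Each of its paths, weighted by its own contributions to the numbers $n_v$, describes the standard $S^1\times S^2$ (see Section~\ref{sec:sums}). Fill each of these by $S^1\times B^3$, take fiber sums at the shared vertices, and attach $b_v-n_v$ Weinstein $2$-handles along Legendrian fibers at each $v$. If $G$ has no edges, we begin with one copy of $S^1\times B^3$, of weight $0$. We obtain a Weinstein filling $W_\Delta$ of $(M_G,\xi_G)$, with $\chi(W_\Delta)=\sum_v(b_v-n_v)$.

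\begin{theorem}\label{thm:trees}
For every sided tree $G$ with arbitrary integer weights, $\Delta\mapsto W_\Delta$ is a bijection from the admissible triangulations of $G$ to the equivalence classes of minimal marked fillings of $G$.
\end{theorem}

For rational singularities this accounts for all fillings of all contact structures.

\begin{theorem}\label{thm:main}
Let $Y$ be the link of a rational surface singularity, with minimal resolution graph $G$, and let $\xi$ be any fillable contact structure on $-Y=M_G$.
\begin{enumerate}
\item There is a choice of sides on $G$ for which $\xi$ is contactomorphic to $\xi_G$.
\item Up to symplectic deformation equivalence, the minimal fillings of $(-Y,\xi)$ are exactly the domains $W_\Delta$ with $\Delta$ admissible.
\item $W_\Delta$ and $W_{\Delta'}$ are diffeomorphic if and only if an automorphism of the weighted tree $G$, not necessarily preserving sides, carries $\Delta$ to $\Delta'$.
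\end{enumerate}
\end{theorem}

In particular there are finitely many minimal fillings. The structures $\xi_G$ are planar, but planarity alone does not imply this \cite{Bay}. We make no claim about $Y$ with its own orientation, except when it is a lens space. Thus the case $e_0\leq-3$ of \cite{CL} is not addressed here.

\subsection{Lens spaces}
If $G$ is a chain with $[b_1,\dots,b_k]=p/(p-q)$, then $M_G=L(p,q)$. The edges are the basic slices in Honda's description \cite{Hon1}, and a vertex with both edges on one side is a mixed torus. For a straight chain, admissible triangulations are Lisca's zero tuples. In general no path can run through a mixed vertex. So every $W_\Delta$ is a fiber sum, at the mixed vertices, of fillings of straight chains. This is the decomposition behind Theorem~\ref{thm:CL}.

\subsection{Seifert fibered spaces over $S^2$}
Let $0<r_i<1$. The space $M(e_0;r_1,\dots,r_n)$ is $M_G$ for the star with central weight $e_0+n$ whose legs are the continued fractions of the numbers $1/(1-r_i)$. When $e_0\geq0$ we have $b_v\geq\deg v$ everywhere, strictly at the leaves, so $G$ is rational. Theorem~\ref{thm:main} then applies to every contact structure, for any number of singular fibers.

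For example, $M(0;\frac1{p_1},\frac1{p_2},\frac1{p_3})$ carries six universally tight structures for which the question of uniqueness is left open in \cite{CL}. They are included in the next statement.

\begin{corollary}
A tight contact structure on $M(0;\frac1{p_1},\frac1{p_2},\frac1{p_3})$, $p_i\geq2$, has more than one minimal filling, up to deformation equivalence, if and only if two of the $p_i$ equal $2$ and their legs lie on opposite sides of the center.
\end{corollary}

\begin{proof}
All tight structures here are fillable \cite{GLS}. The center has weight $3$, and the $i$th leg has $p_i-1$ vertices of weight $2$. The partition into single edges is admissible. A longer path contributes at least $2$ at each end, so each end is a leaf or the center. If it ends at the center, the other two edges there must belong to one path. So any other admissible triangulation has a path through the center whose ends are leaves. Both ends lie in just one triangle, which forces the path to have three vertices. Conversely, such a path and the remaining single edges form an admissible triangulation, whose filling has smaller Euler characteristic.
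\end{proof}

\begin{remark}
When $e_0>0$, the surplus central weight can be shared among the legs. This gives fillings which are missing from the statement on thoroughly mixed structures in \cite{CL}, where the surplus is assigned to the last leg. For instance, in the Stein diagram given there for $M(\frac13,\frac12,\frac32)$, take all stabilizations positive. The $1$-handle and the handles on $K_1$ and $K_3$ fill the universally tight $L(4,1)$, and can be replaced by a rational homology ball.
\end{remark}

\subsection{Related work}
Pairs of complementary legs govern the existence of fillings in work of Lecuona--Lisca \cite{LL} and Matkovi\v c \cite{Mat}, and rational ball fillings in work of Etnyre--Ozbagci--Tosun \cite{EOT1,EOT2}. Our paths through a vertex extend that pattern. Christian--Shah \cite{CS} apply mixed tori to plumbed manifolds.

We replace a filling by a ruled surface over a disk, following McDuff \cite{McD} and Wendl \cite{Wen}, with a cap in the spirit of spine removal \cite{LVW}. We then split the ruled surface by an elementary argument about arcs (Lemma~\ref{lem:arc}) and a count of Dehn twists of the kind used by Plamenevskaya--Van Horn-Morris \cite{PV}. Theorem~\ref{thm:main}(1) extends the twisting number arguments of Wu \cite{Wu} and Ghiggini \cite{Ghi2} to trees. Neither Theorem~\ref{thm:CL} nor Menke's theorem is used.

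\section{Proofs}

\subsection{Fiber sums}\label{sec:sums}
A round handle is the product of an annulus in $T^*S^1$ with a $2$-dimensional Weinstein $1$-handle. It is attached equivariantly, and its effect on the base surfaces is the connected sum of $(\Sigma_v',\gamma_v')$ and $(\Sigma_v'',\gamma_v'')$. Moving an attaching fiber along $\gamma_v$ is a deformation. Hence fiber sum is well defined on equivalence classes, and is commutative. It is also associative, because both ways of summing $W_1,W_2,W_3$ at one vertex can be formed by attaching $W_1$ and $W_3$ to two fibers of $W_2$.

Attaching a $2$-handle along a fiber is the fiber sum with $B^4$, marked by the circle action of weights $(1,-1)$. It raises $b_v$ by one, and contact $(+1)$-surgery on a fiber lowers $b_v$ by one. It follows that $W_\Delta$ does not depend on the order of its construction, and that a fiber sum of $W_{\Delta'}$ and $W_{\Delta''}$ is $W_{\Delta'\cup\Delta''}$.

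A \emph{zero tuple} $(n_1,\dots,n_k)$ is one obtained from $(0)$ by the blow-ups
\[
(\dots,a,b,\dots)\mapsto(\dots,a+1,1,b+1,\dots),\qquad(\dots,a)\mapsto(\dots,a+1,1).
\]
Zero tuples correspond bijectively to triangulations of the polygon with vertices $*,v_1,\dots,v_k$. Each blow-up adds a triangle, and $n_i$ counts the triangles at $v_i$ \cite{Ste}. Cutting along the diagonals at $*$ identifies these with the triangulations of the straight path $v_1,\dots,v_k$ in the sense of Definition~\ref{def:tri}, with the same numbers $n_i$. For a straight path weighted by a zero tuple, $\xi_G$ is torus-invariant and its slope turns through exactly $\pi$. So it is the standard structure on the boundary of $S^1\times B^3\subset\mathbb C^*\times\mathbb C$.

A marking determines the closed manifold $W\cup X_G$, together with the classes $\pm B_v$. The \emph{support} of a homology class is the set of $v$ for which it has nonzero intersection with $B_v$.

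\begin{lemma}\label{lem:invariant}
The manifold $W_\Delta\cup X_G$ is a connected sum of copies of $\overline{\mathbb{CP}}{}^2$. The supports of its classes of square $-1$ are the triangles of $\Delta$, the pairs of endpoints of the paths of $\Delta$, and some single vertices. In particular, the marked filling $W_\Delta$ determines $\Delta$.
\end{lemma}

\begin{proof}
For a zero tuple, $X_G$ is an iterated blow-up of $D^2\times S^2$, and its union with $S^1\times B^3$ is the corresponding blow-up of $S^4$. Each exceptional class is supported on the vertices, other than $*$, of the triangle added at that step. For $B^4$ we get $\overline{\mathbb{CP}}{}^2$, with a generator supported at one vertex.

A tubular neighborhood of $f_v$ is half of the boundary of the ball in $X_G$ lying over a disk of $B_v$. Thus a fiber sum of fillings gives the connected sum of the closed manifolds, with $B_v=B_v'\pm B_v''$. Finally, the only classes of square $-1$ in a negative definite diagonal lattice are the basis vectors and their negatives.
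\end{proof}

\subsection{Open books}\label{sec:books}
Let $K$ be a Legendrian fiber at $v$, and take the fiber sum with the path of weights $(1,1)$. This adds a leaf $w$ of weight $1$ and raises $b_v$ by one. It does not change the contact manifold, since it replaces a standard neighborhood of $K$ by a tight solid torus with the same meridian and dividing set. That meridian is $f_w-f_v$, and a Legendrian fiber at $w$ is a core with twisting $-1$. Hence it is a stabilization of $K$, whose sign records the side on which $w$ was attached. Consequently any branch can be attached at $v$ by repeatedly taking push-offs, stabilizing them, and performing contact $(\pm1)$-surgeries on push-offs, as in \cite{DG}.

If $K$ is a homologically essential curve on a page of an open book, all of this can be done on pages \cite{Etn,Sch}. Push-offs lie on nearby pages, and the surgeries add Dehn twists. To stabilize a curve, we join it to the binding by an arc on the appropriate side, stabilize the open book along a trivial arc there, and slide the curve over the new $1$-handle. This splits off a new hole and adds a right-handed twist around it.

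Let $P$ be planar, with distinct boundary components $x,y,z$. Capping off all the others defines a homomorphism $\ell_{xy|z}\colon\Mod(P)\to\mathbb Z$. Its value on a right-handed twist is $1$ if the curve separates $z$ from both $x$ and $y$, and is $0$ otherwise.

Fix a vertex $v$, and call its sides \emph{upper} and \emph{lower}. Let $A$ be an annulus with boundary components $e$ and $o$, and let $\tau$ be the right-handed twist about its core.

\begin{lemma}\label{lem:book}
Suppose all edges at $v$ are upper. Then $\xi_G$ is supported by a planar open book $(P,\phi)$ with $P=A\natural H$, where $H$ is attached along an arc of $o$. The core of $A$ is a Legendrian fiber $K$ at $v$, and $e$ lies on its lower side. If $v$ has exactly one edge, then $H$ has a hole $a$ such that
\begin{equation}\label{eq:count}
\ell_{eo|a}(\phi)=1,\qquad \ell_{ao|x}(\phi)=1\quad\text{for all }x\neq e,o,a .
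\end{equation}
\end{lemma}

\begin{proof}
Start from the open book $(A,\mathrm{id})$ of $S^1\times S^2$, whose binding consists of a lower fiber $e$ and an upper fiber $o$. Attach the branches as above, and adjust $b_v$ by a power of $\tau$. The first stabilization in a branch splits a hole $a$ from $o$. Every curve representing a fiber of this branch runs once through the resulting $1$-handle, whose two sides lie on $a$ and $o$. Using a fresh cocore of this handle each time, we make all later stabilizations of the branch at $a$ or at $o$.

For a single branch, the twists in $\phi$ are then as follows. There is one around each later hole $x$. There is one around $a$ together with the holes split from $a$. There are powers of twists about fibers of the branch, which separate $\{e,a\}$ from $o$, and there is a power of $\tau$. This gives \eqref{eq:count}.
\end{proof}

\subsection{Caps}
A \emph{leg} at $v$ is a branch $w_1,\dots,w_l$ such that $v,w_1,\dots,w_l$ is a straight path. It describes a torus-invariant solid torus. The angle from $f_v$, through $f_{w_1},\dots,f_{w_l}$, to its meridian is less than $\pi$ exactly when the leg is negative definite. If the angle equals $\pi$, a Legendrian fiber at $v$ bounds a disk with zero twisting. If it is larger, some invariant torus has meridional slope. So \emph{all legs of a fillable tree are negative definite}.

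Let $(P,\phi)$ and $K$ be as in the first part of Lemma~\ref{lem:book}. We also allow ourselves to multiply $\phi$ by $\tau^r$, and to choose some negative definite legs. Now write $G$ for the tree obtained by adding $r$ to $b_v$ and attaching these legs on the lower side of $v$.

Cap each boundary component $x$ of $P$ by a disk $D_x$, and form the mapping torus of the resulting sphere over the boundary of a disk $D$. Let $U$ be the union of an inward collar of this mapping torus, the products $D\times D_x$, and the linear plumbings of the legs. The latter are plumbed to $D\times D_e$ at distinct points of $D$. We write $\partial U$ for the mapping torus and $\Gamma_x=D\times\{0\}\subset D\times D_x$. Let $\cD$ be the union of the $\Gamma_x$ and the spheres of the legs.

\begin{definition}
A \emph{convex structure} is a symplectic form $\omega$, with a primitive $\Lambda$ defined off $\cD$ in a neighborhood of $\partial U\cup\cD$, such that
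\begin{enumerate}
\item the components of $\cD$ and the spheres in $\partial U$ are positive for $\omega$, and are $\omega$-orthogonal where they meet;
\item $\Lambda$ is a positive contact form on $\partial U\setminus\cD$;
\item near $\cD$, the form $\Lambda$ is locally the sum of a smooth form and a combination, with negative coefficients, of forms $d\arg u$. Here the $u$ are oriented defining functions of the local branches of $\cD$, and every branch occurs.
\end{enumerate}
\end{definition}

Let $h$ be a function which is locally $\sum\log|u_i|^2$ plus a smooth function, with one term for each branch. As in \cite[Section 4]{Sei}, the Liouville field $V$ satisfies $dh(V)<0$ near $\cD$. Indeed, each branch contributes a negative term of order $|u_i|^{-2}$. The cross terms at a node are $o(|u_1|^{-1}|u_2|^{-1})$ by orthogonality, and all other terms are $O(\sum|u_i|^{-1})$. So for $R\gg0$ the region $\{h\geq-R\}$ has convex boundary after its corners are rounded. This holds uniformly in compact families.

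\begin{lemma}\label{lem:cap}
This contact boundary has a marking of type $G$, well defined up to deformation and preserved along paths of convex structures.
\end{lemma}

\begin{proof}
The germs of convex structures form a weakly contractible space. Along $\cD$ the conditions are convex once the $\omega$-normal planes are fixed, and these planes are a contractible choice. Along $\partial U$, any convex combination satisfies the conditions after we add a large multiple of $g(|z|)\,d\arg z$ to $\Lambda$, where $g$ is supported near $\partial D$ and increasing. Here we use that the characteristic field of $\partial U$ is tangent to each $\partial\Gamma_x$, so that $\Lambda$ is bounded on it. By Gray's theorem, it is enough to mark one model.

In the model, $\Lambda=\lambda+\beta$ away from the legs. Here $\lambda$ is a fiberwise Liouville form which is rotation invariant on $A\cup D_e$, vanishes there only along the core of $A$, and equals $(\rho^2-c_x)\,d\theta$ near the center of $D_x$. The form $\beta$ is a large Liouville form on the base. With no legs, this is the Thurston--Winkelnkemper construction. Near a leg we use the toric form with residue $-c_i$ on its $i$th sphere, where $c_0=c_e\gg c_1\gg\dots\gg c_l>c_{l+1}=0$. The areas $2\pi(c_{i-1}-b_{w_i}c_i+c_{i+1})$ are then positive. On $\Gamma_e$ we accordingly take $\beta=(\rho^2-c_1)\,d\theta$ on a disk around the plumbing point which extends beyond $\rho^2=c_1$.

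Let $N$ be the part of the contact boundary consisting of the tube around $\Gamma_e$ and the legs, together with an invariant neighborhood of the annulus from $e$ to $K$ in one page. It is invariant under the circle which rotates $D_e$. When $r=0$ and there are no legs, $N$ is a standard neighborhood of $K$, and we may assume that this action agrees with that of the marking. Inserting $\tau^r$ or a leg changes only $N$. The former adds $r$ to the weight. The latter replaces a neighborhood of a lower fiber by the toric solid torus of the leg. There $\Lambda(f_v)\neq0$, because the leg is definite and the $c_i$ decrease rapidly. So the slope passes once through $f_{w_1},\dots,f_{w_l}$ on its way to the meridian, and we have a marking of type $G$.
\end{proof}

Moving the plumbing points by a diffeomorphism of $\Gamma_e$ acts equivariantly within $N$, so it does not affect the marking.

\subsection{Rulings}
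We keep the notation of the previous subsection.

\begin{definition}
A \emph{ruling} is a compact $4$-manifold $Z$ containing $U$ as a neighborhood of $\partial Z\cup\cD$, with a smooth map $\pi\colon Z\to D$ extending the boundary fibration, such that
\begin{enumerate}
\item $\pi$ is a sphere bundle away from finitely many interior fibers, near which it is identified with an iterated complex blow-up of $D\times\mathbb{CP}^1$;
\item the $\Gamma_x$ are sections, and the legs lie in fibers;
\item every other component of a singular fiber is a $(-1)$-sphere meeting $\cD$.
\end{enumerate}
A convex structure with $\omega$ defined on all of $Z$ is \emph{compatible} if $\omega$ is positive on the fibers and tames the complex structure near the critical set of $\pi$.
\end{definition}

We will use three standard facts about singular fibers. Such a fiber can be blown down to any chosen component of multiplicity one. A $(-1)$-sphere of multiplicity one meets exactly one other component. Two $(-1)$-spheres which meet make up the whole fiber.

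\begin{lemma}\label{lem:forms}
Every ruling has a compatible convex structure with $\Lambda$ defined on all of $Z\setminus\cD$. All compatible convex structures give equivalent marked fillings $W(Z)=\{h\geq-R\}$.
\end{lemma}

\begin{proof}
This is the argument of Thurston and Gompf \cite[Theorem 10.2.18]{GS}. Give the components of $\cD$ the coefficients $c_x,c_i$ used above. By (3), the resulting divisor is positive on every component of every fiber. Fix a $1$-form $\Theta$ on $Z\setminus\cD$ with the corresponding poles and with $d\Theta$ smooth. Near each fiber, $d\Theta$ is cohomologous to a form with the required positivity and orthogonality; near a singular fiber we use a symplectic plumbing. These forms have primitives which differ from $\Theta$ by smooth forms. Patch them by a partition of unity on $D$ to get $\lambda$. Then $\Lambda=\lambda+\kappa\pi^*\beta$ works for any Liouville form $\beta$ on $D$ and $\kappa\gg0$. The construction allows us to prescribe $\lambda$ over $\partial D$ and to make it standard near the sections away from the legs.

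Given two compatible structures, first add $\kappa\pi^*\beta$ to both primitives and $\kappa\pi^*d\beta$ to both forms, letting $\kappa$ grow. Then interpolate linearly. Near the critical set all these forms tame the same complex structure. Elsewhere they are symplectic, and convex at the boundary, once $\kappa$ is large. Orthogonality is preserved because $\pi^*d\beta$ annihilates vertical vectors.
\end{proof}

We need a form of McDuff's theorem for non-generic almost complex structures.

\begin{lemma}\label{lem:ruled}
Let $J$ be a tame almost complex structure on a closed connected symplectic $4$-manifold, and let $F$ be an embedded $J$-sphere with $F^2=0$. Then the manifold is a disjoint union of connected $J$-curves, with multiplicities, in the class $F$. All but finitely many form a smooth sphere bundle. The others are transverse unions of embedded spheres, with the weighted graphs of blown-up fibers.
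\end{lemma}

\begin{proof}
By \cite{McD}, we have $b^+=1$ and there is a stable curve in the class $F$ through every point. Each component $C$ of such a curve has $C\cdot F=0$, by positivity of intersections. The form on $F^\perp$ is negative semidefinite, with kernel spanned by $F$. Hence two of these curves are disjoint or equal, the components of a reducible one have negative square, and only finitely many are reducible.

Let $g(C)\geq0$ be the genus given by the adjunction formula, which vanishes exactly for embedded spheres. If $F=mC$, then $2=m(2-2g(C))$, so $m=1$ and $g(C)=0$. These curves form a bundle by automatic transversality. A reducible curve has a component $E$ with $c_1(E)>0$, which must be a $(-1)$-sphere. Replace each other class $C$ by $C+(C\cdot E)E$. This raises its genus by $\binom{C\cdot E}{2}$ and gives a shorter decomposition of $F$ with the same numerical properties. By induction it is that of a blown-up fiber. Thus all genera vanish, $C\cdot E\leq1$, and $E$ meets either one component or two disjoint ones.
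\end{proof}

\begin{proposition}\label{prop:ruling}
Every minimal marked filling $W$ of $G$ is equivalent to $W(Z)$ for a ruling $Z$.
\end{proposition}

\begin{proof}
Use the marking to glue $W$, after scaling and adding a collar, to a thin model neighborhood $U$. Call the result $Z$. Its boundary is fibered by symplectic spheres, so $Z$ can be closed up symplectically \cite{Eli}. Choose a tame $J$ for which $\cD$ and the spheres foliating a collar of $\partial Z$ are holomorphic, and which is generic elsewhere.

By Lemma~\ref{lem:ruled}, $Z$ is a union of curves in the fiber class. Each meets each $\Gamma_x$ once, as this holds near the boundary. The legs have zero intersection with the fiber class, so they lie in fibers. Any other component of a singular fiber has $c_1\geq1$ by genericity, and so is a $(-1)$-sphere. It meets $\cD$ because $W$ is minimal.

Perturb these $(-1)$-spheres to make their intersections orthogonal \cite[Lemma 2.3]{Gom}. Identify a neighborhood of each singular fiber with any complex model having the same graph, so that the normal planes are complex lines and the sections are holomorphic disks. This complex structure is tame near the fiber, and we extend it to a new $J$ as before. There are no new singular fibers, by the Euler characteristic of $Z$. Projection along the fibers to $\Gamma_o\cong D$ is now a ruling, with which the given convex structure is compatible.
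\end{proof}

We compute monodromies in $\Mod(P)$, using trivializations of the normal bundles of the sections over $D$.

\begin{lemma}\label{lem:monodromy}
The monodromy around a singular fiber is a product of right-handed twists about disjoint curves. Each boundary component $x\neq e$ lies in a complementary region adjacent to exactly one of these curves. If the fiber contains a leg, the region containing $e$ contains no other boundary component.
\end{lemma}

\begin{proof}
A singular fiber with no leg consists of two $(-1)$-spheres and gives a single twist. In a fiber with a leg, $\Gamma_e$ meets the first sphere of the leg, and every other section meets a $(-1)$-sphere of multiplicity one outside the leg. Blow down $(-1)$-spheres disjoint from the sections for as long as possible. This does not alter the monodromy. Nor does it alter the spheres meeting the other sections, since two intersecting $(-1)$-spheres would be the whole fiber.

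Now every $(-1)$-sphere meets a section, and so has multiplicity one. Blowing one down passes its sections to its only neighbor, so this property persists. Hence all multiplicities are one. The fiber is nodal, and the curves are its vanishing cycles.
\end{proof}

\subsection{Splitting a filling}
Let $P'=A\natural H'$ and $P''=A\natural H''$ be pages as in Lemma~\ref{lem:book}, where we allow $P''=A$. Put $P=H'\natural A\natural H''$. Suppose that $Z'$ and $Z''$ are rulings over $D'$ and $D''$ with these pages and monodromies $\phi'$ and $\phi''$. Add to $Z'$ one parallel copy of $\Gamma_o$ for each hole of $H''$, treat $Z''$ similarly, and glue the two along a fiber. We obtain their \emph{sum} $Z$, a ruling with page $P$ and monodromy $\phi'\phi''$.

Conversely, suppose a ruling has a system of vanishing paths for which the curves of the first several fibers lie in $P'$ and those of the others lie in $P''$. Then it is a sum. Indeed, over the first part of the base, the disk containing $o$ and $H''$ is carried along as a trivial bundle, and similarly over the second part.

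\begin{lemma}\label{lem:sum}
The filling $W(Z)$ is the fiber sum of $W(Z')$ and $W(Z'')$. This holds as marked fillings, for a marking of the open book $(P,\phi'\phi'')$ which depends neither on the rulings nor on how legs and powers of $\tau$ are divided between them.
\end{lemma}

\begin{proof}
Give $P$ a Weinstein structure in which $H'$ and $H''$ consist of $1$-handles attached to $A$ along $o$. Choose the structures of Lemma~\ref{lem:forms} on $Z'$ and $Z''$ to be products near $\Gamma_o$ and near the gluing fibers. Attach $H''\times D'$ to $W(Z')$ and $H'\times D''$ to $W(Z'')$. These are unions of Weinstein $1$-handles. Then join the two manifolds by the product of $P$ with a $2$-dimensional $1$-handle. The resulting Liouville form has the form $\lambda+\kappa\pi^*\beta$, so we have built $W(Z)$.

The last product consists of one $(i+1)$-handle for each $i$-handle of $P$; compare \cite{Avd}. The part coming from $A$ is the round handle along the two fibers $K$. Each remaining $2$-handle runs once over the corresponding added $1$-handle, and over no other added $1$-handle. These pairs cancel \cite[Proposition 12.22]{CE}, leaving the fiber sum.

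We give $(P,\phi'\phi'')$ the marking of this fiber sum, formed without legs. The canceling handles are attached away from the tubes around $\Gamma_e$ and from the cores of the annuli $A$. They are therefore unaffected by inserting legs or powers of $\tau$. Such insertions take place in the circle-invariant region made of the two regions $N$ and the round handle, which contains the region $N$ of the sum. So the markings agree with those of Lemma~\ref{lem:cap}.
\end{proof}

We recall a consequence of the right-veering property \cite{HKM}. If a product of right-handed twists fixes the isotopy class of a properly embedded arc, then every one of the curves can be isotoped off that arc. This is because each twist moves the arc weakly to the right, and strictly if its curve meets the arc essentially.

\begin{lemma}\label{lem:arc}
Let $\phi'\in\Mod(P')$ and $\phi''\in\Mod(P'')$. Every ruling with page $P$ and monodromy $\phi'\phi''$ is a sum of rulings with monodromies $\phi'\tau^r$ and $\tau^{-r}\phi''$, for some $r\in\mathbb Z$.
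\end{lemma}

\begin{proof}
Let $\alpha'$ and $\alpha''$ be the arcs along which $H'$ and $H''$ are attached. Then $\phi'$ fixes $\alpha''$ and $\phi''$ fixes $\alpha'$. In $\overline P=P\cup D_e$ these arcs are parallel, and we call their isotopy class $\alpha$. The image of $\phi'\phi''$ in $\Mod(\overline P)$ fixes $\alpha$. So the curves of each singular fiber can be isotoped off $\alpha$ in $\overline P$.

Remove small disks around the critical values from $D$. Over what remains we have a $\overline P$-bundle with the section $\Gamma_e$. The space of arcs in the class $\alpha$ is contractible, so we may choose such an arc $\alpha_z$ in every fiber, with prescribed values over the boundary of the base. Over each small circle we take a fixed arc missing the vanishing cycles and the section. Divide $\partial D$ into two halves, along which $\phi'$ and $\phi''$ occur, with the base point at a junction. We take $\alpha_z=\alpha''$ on the first half and $\alpha_z=\alpha'$ on the second. At each junction, the arc sweeps across the rectangle between these two and crosses the section once.

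For a generic choice, $\{z:\Gamma_e(z)\in\alpha_z\}$ is a compact $1$-manifold whose boundary is the two junctions. It therefore contains an arc $\eta$ joining them. This arc cuts $D$ into disks $D'$ and $D''$. Pushing $\alpha_z$ off the section toward $H''$ along $\eta$, we obtain a family of arcs over $\partial D'$ which misses the section. Thus the monodromy around $\partial D'$ fixes $\alpha''$ in $P$ itself, and all vanishing cycles over $D'$ miss $\alpha''$. In the same way, those over $D''$ miss $\alpha'$.

By Lemma~\ref{lem:monodromy}, one curve of each fiber separates $o$ from all its other curves. So the curves of a fiber over $D'$ lie all in $P'$ or all in $H''$. Those of a fiber over $D''$ lie all in $H'$ or all in $P''$. Interchanging fibers whose curves have disjoint supports, we first put them in the order $P',H'',H',P''$, and then in the order $P',H',H'',P''$. Hence the ruling is a sum, with monodromies $\psi'\in\Mod(P')$ and $\psi''\in\Mod(P'')$.

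Capping the holes of $H''$ is a retraction $\Mod(P)\to\Mod(P')$ which takes $\Mod(P'')$ to the powers of $\tau$. Applying it to $\psi'\psi''=\phi'\phi''$ gives $\psi'=\phi'\tau^r$, and so $\psi''=\tau^{-r}\phi''$.
\end{proof}

\begin{proposition}\label{prop:split}
Suppose that $G$ is neither a single vertex nor a straight path. Then every minimal marked filling of $G$ is equivalent to a fiber sum of exact marked fillings of two trees with fewer edges.
\end{proposition}

\begin{proof}
Call a vertex \emph{crowded} if it has two edges on the same side. There is such a vertex, and since $G$ is a tree we can choose one, $v$, with at most one branch containing another crowded vertex. All other branches at $v$ are legs. Name the sides so that every lower branch is a leg. These legs are negative definite, since a filling exists.

Suppose that $v$ has at least two upper edges. Divide the upper branches into two nonempty groups, apply Lemma~\ref{lem:book} to each, and use the open book $(P,\phi'\phi'')$ of Lemma~\ref{lem:sum}. Proposition~\ref{prop:ruling} and Lemmas~\ref{lem:arc} and~\ref{lem:sum} give the required fiber sum. The summands are exact by Lemma~\ref{lem:forms}.

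Otherwise $v$ has at most one upper edge and at least two lower legs. Take $P=P'$ from Lemma~\ref{lem:book} and $P''=A$, and choose a ruling for the filling. The legs lie in distinct fibers, because each meets $\Gamma_e$. We claim that for one of these fibers, all $x\neq e$ lie in a single region of Lemma~\ref{lem:monodromy}.

This is clear if there is no upper edge. If there is one, we use \eqref{eq:count}, noting that every fiber contributes nonnegatively to each $\ell$. A fiber with a leg which puts $a$ and $o$ in different regions contributes to $\ell_{eo|a}$. So there is at most one such fiber. Choose a fiber with a leg for which $a$ and $o$ share a region, and suppose that some $x\neq e$ lies in another. The curves bounding these two regions are distinct, since $e$ lies in a third. Both separate $x$ from $a$ and $o$, which contradicts $\ell_{ao|x}=1$. This proves the claim.

The curves of this fiber are all parallel to $e$. Taking it last, we write the ruling as a sum whose second term has page $A$ and exactly one leg. Lemma~\ref{lem:sum} finishes the proof.
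\end{proof}

\subsection{The classification for trees}

\begin{proof}[Proof of Theorem~\ref{thm:trees}]
The map is injective by Lemma~\ref{lem:invariant}. By Proposition~\ref{prop:split}, Section~\ref{sec:sums} and induction on the number of edges, it remains to prove surjectivity for a straight path or single vertex $v_1,\dots,v_k$, with weights $b_1,\dots,b_k$. It suffices to bound the number of minimal marked fillings by the number of zero tuples $n$ with $n_i\leq b_i$. The count is that of Lisca \cite{Lis}; we repeat it to keep track of the marking.

Take $v=v_1$ and regard $v_2,\dots,v_k$ as a lower leg, so that $(P,\phi)=(A,\tau^{b_1})$. Consider a ruling. Each singular fiber with no leg is a pair of $(-1)$-spheres separating $\Gamma_e$ from $\Gamma_o$, and has monodromy $\tau$. If $k=1$, there are exactly $b_1$ of these.

If $k\geq2$, there is one further singular fiber. It consists of the leg with $(-1)$-spheres attached, one of which, $E$, meets $\Gamma_o$. Blow down the others, so that the weights of the leg become $n_i\leq b_i$ for $i\geq2$. Then blow down the leg, leaving $E$. Let $n_1$ be the number of these last blow-downs which meet $\Gamma_e$. Reading the process backward shows that $(n_1,\dots,n_k)$ is a zero tuple. Each blow-up on $\Gamma_e$ multiplies the monodromy by $\tau$, so there are $b_1-n_1\geq0$ other singular fibers.

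The sphere $E$ is the whole fiber as soon as its square reaches zero. It is therefore attached to the last sphere blown down, which corresponds to the third vertex of the triangle on the side $*v_1$. Hence $n$ determines all the singular fibers, and the components met by the sections.

Given two fillings with the same $n$, choose the same complex models in Proposition~\ref{prop:ruling}. The identification near the singular fibers extends over the rest of $D$, because the group of diffeomorphisms of $S^2$ fixing two points is connected. It respects the markings, which in this case are given by the circle action on the whole model boundary. The fillings are equivalent by Lemma~\ref{lem:forms}.
\end{proof}

\subsection{Rational singularities}
Now let $G$ be the minimal resolution graph of a rational singularity. We use convex surface theory as in \cite{Hon1}. If $G$ is one vertex, then $M_G=L(b,b-1)$ has a unique tight structure, which is $\xi_G$. So we assume that $G$ has an edge.

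\begin{lemma}\label{lem:twist}
If $\xi$ is tight, then after an isotopy $M_G$ is a union of disjoint copies of the $M_v$, each with convex boundary and dividing slope $f_v$, and one layer $T^2\times I$ for each edge.
\end{lemma}

\begin{proof}
Consider Legendrian links isotopic to the link with one fiber in each $M_v$, whose components $K_v$ have twisting $-m_v\leq0$ relative to the fibration framing. Choose one minimizing $\sum m_v$. Thicken each $T_{vw}$ to a layer with convex boundary, disjoint from the link.

By minimality, every boundary-parallel convex torus in this layer has dividing set meeting $f_v$ at least $2m_v$ times. Suppose that the number is larger on a component of $\partial M_v$. A vertical annulus from a ruling curve to $K_v$ then gives a bypass, and attaching it lowers the number. So we may assume that it is exactly $2m_v$ on each component of each $\partial M_v$. We must show that all $m_v$ vanish.

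Suppose $m_v>0$. Orient the dividing curves of a torus in parallel, and consider half of their total class. On the two boundaries of the layer from $v$ to $w$ this class is, up to sign,
\[
m_vf_w+x_wf_v\qquad\text{and}\qquad yf_w\pm m_wf_v,\quad y\geq m_v .
\]
The layer contains convex tori of all intermediate slopes, but none of slope $f_v$. By \eqref{eq:turn}, it follows that $x_w/m_v\geq\pm m_w/y$. Hence $x_w\geq-m_w$.

Cut $M_v$ into a solid torus along $\deg v-1$ vertical convex annuli bounded by ruling curves. Their dividing sets have no boundary-parallel arcs, again by minimality. After edge-rounding, half of the dividing set of this solid torus is $m_v\mu+cf_v$, where $\mu=b_vf_v-\sum f_w$ is the meridian and
\[
c=-\sum_{w\sim v}x_w-b_vm_v+\deg v-1 .
\]
In this convention, a standard neighborhood of a fiber with twisting $-m_v$ has $c=1$. If $c=0$, the structure is overtwisted. If $c<0$, the solid torus contains a convex torus of slope $f_v$, contrary to minimality. Thus $c\geq1$, and
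\begin{equation}\label{eq:ineq}
b_vm_v-\sum_{w\sim v}m_w\leq\deg v-2\qquad\text{whenever }m_v>0 .
\end{equation}

On the resolution, let $\mathcal K$ be the canonical divisor, and put $B=\sum B_v$ and $C=\sum m_vB_v$. Suppose $C\neq0$. Since $(\mathcal K+B)\cdot B_v=\deg v-2$, inequality \eqref{eq:ineq} says that $\mathcal L=\cO_C(\mathcal K+B+C)$ has nonnegative degree on every component of $C$. Rationality gives $H^1(\cO_C)=0$, so line bundles on $C$ are determined by their degrees \cite[Theorem 1.7]{Art}. Thus $\mathcal L$ is the bundle of an effective divisor, possibly empty, cut out by transverse disks. In particular $H^0(\mathcal L)\neq0$.

On the other hand, $H^0(\mathcal L)$ is dual to $H^1(\cO_C(-B))$, which is a quotient of $H^1(\cO(-B))$. The latter vanishes, because $H^1(\cO)=0$ and $H^0(\cO)\to H^0(\cO_B)=\mathbb C$ is onto. This contradiction shows that $C=0$.
\end{proof}

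\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Apply Lemma~\ref{lem:twist}, and absorb nonrotative layers into the $M_v$ so that each boundary torus has two dividing curves. The boundary slopes of each layer form a basis. By \cite[Theorem 2.2]{Hon1}, the layer is a basic slice or is not minimally twisting. In either case it is a torus-invariant model with its boundary perturbed to be convex, and we can make this perturbation invariant under the adjacent fiber circle. A tight structure on $M_v$ with vertical dividing curves is isotopic to a circle-invariant one \cite{Gir,Hon2}. Cut each layer along a torus of slope $f_v+f_w$. We then have all the conditions of Definition~\ref{def:marking}, except that $\gamma_v$ is only known to be a nonempty union of circles.

Suppose that some $\gamma_v$ is disconnected. Choose such a $v$ with at most one branch containing another such vertex. After the holes of $\Sigma_v$ are filled in, at least two components of the complement of $\gamma_v$ are disks. Choose one, $O$, which does not contain the hole of that branch. Delete the branches attached in $O$, and fill in their holes invariantly.

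The resulting contact manifold $(M_0,\xi_0)$ is overtwisted, whatever the weight at $v$. To see this, let $O'$ be the region adjacent to $O$, and write $\xi_0=\ker(d\theta+\beta)$ over it. The form $d\beta$ has infinite area near $\partial O$ and also near another component of $\gamma_v$. As a disk grows from $O$ into $O'$, the integral of $\beta$ over its boundary therefore takes every real value. When it is zero, the boundary lifts to a Legendrian curve bounding a disk with zero twisting.

The deleted branches are marked in the sense of Definition~\ref{def:marking}. So $(M_G,\xi)$ is recovered from $(M_0,\xi_0)$ by the procedure of Section~\ref{sec:books}, applied to fibers over $\partial O$. Choose an open book for $M_0$ with these fibers as homologically essential curves on a page, and carry out the procedure there. Now cap off all the new holes. The stabilization twists become trivial, and the remaining new twists become twists about the original fibers. Thus the capped open book supports $\xi_0$ with some other weight at $v$, which is overtwisted.

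By Baldwin \cite{Bal}, if a capped open book has vanishing contact invariant $c^+$, then so does the original one. A fillable structure has $c^+\neq0$ \cite{Ghi1}, so we have a contradiction. Hence every $\gamma_v$ is a single circle, and $\xi=\xi_G$ for the sides which these circles define.

(2) This follows from (1) and Theorem~\ref{thm:trees}.

(3) Every diffeomorphism of a singularity link is isotopic to one preserving the plumbing structure of its minimal good resolution \cite[Section 9]{PP}. For a rational singularity this is the minimal resolution. So a diffeomorphism $W_\Delta\to W_{\Delta'}$ extends over $X_G$, and permutes the classes $\pm B_v$ by an automorphism of the weighted tree. By Lemma~\ref{lem:invariant}, this automorphism takes $\Delta$ to $\Delta'$.

Conversely, suppose that there is such an automorphism. The two fillings are then assembled from the same smooth pieces along the same framed fibers, and can differ only in how the orientations of these fibers are matched. Complex conjugation on $S^1\times B^3\subset\mathbb C^*\times\mathbb C$, followed by a fiber-preserving isotopy, reverses all the attaching fibers of one piece. Since the pieces are joined in the pattern of a tree, these maps correct the matchings one at a time. Hence $W_\Delta$ and $W_{\Delta'}$ are diffeomorphic.
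\end{proof}

\end{document}
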